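\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\DZ}{\mathbb Z}
\newcommand{\DN}{\mathbb N}
\newcommand{\DQ}{\mathbb Q}
\newcommand{\DC}{\mathbb C}
\newcommand{\DF}{\mathbb F}
\newcommand{\DT}{\mathbb T}
\newcommand{\SA}{\mathscr A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CS}{\mathcal S}
\newcommand{\Fl}{\mathcal Fl}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ol}{\overline}
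\newcommand{\ul}{\underline}
\newcommand{\lgl}{\langle}
\newcommand{\rgl}{\rangle}

\begin{document}

\title{Tilting modules and arithmetic torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an irreducible root system of rank $r\ge 74$. We show that for every large prime $p$ the modular and the quantum tilting characters differ at some weight $\lambda$ with $\lgl\lambda+\rho,\alpha_0^\vee\rgl\le r\,p^{1+12/(r-61)}$. So Fiebig's interpolating modules do not give the generations of Lusztig and Williamson, and Andersen's conjecture cannot be repaired by replacing $p^2$ with another power $p^{1+\varepsilon}$ that is independent of the rank. The reason is that tilting modules for a fixed group can detect whether a prescribed polynomial vanishes modulo $p$.
\end{abstract}

\maketitle

\section{Introduction}

Fix an irreducible root system $R$ with weight lattice $X$, Weyl vector $\rho$ and highest coroot $\alpha_0^\vee$. We measure a dominant weight $\lambda$ by
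$$
\|\lambda\|:=\lgl\lambda+\rho,\alpha_0^\vee\rgl .
$$
Let $p$ be an odd prime, different from $3$ in type $G_2$. We write $T(\lambda)$ for the indecomposable tilting module with highest weight $\lambda$ of the simply connected group in characteristic $p$. We write $\theta^1_\lambda$ for the character of its analogue for the quantum group at a complex primitive $p$-th root of unity. The character of $T(\lambda)$ is $\theta^1_\lambda$ plus a sum of $\theta^1_\mu$'s with $\mu<\lambda$.

Let $\SA$ be the localization of $\DZ[v]$ at $(p,v-1)$. For each subset $\Theta$ of $\DN=\{0,1,2,\dots\}$, Fiebig \cite{F1} constructs a module $T_\Theta(\lambda)$ for the quantum group over $\SA$. His main theorem states that $T_\Theta(\lambda)$ has a Weyl filtration, that it is the Weyl module for $\Theta=\emptyset$ and the indecomposable tilting module for $\Theta=\DN$ (see also \cite{F2}), and that for $l\in\Theta$ its character is a sum of quantum tilting characters at a $p^l$-th root of unity. He suggests the characters $\gamma^l_\lambda$ of $T_{\{1,\dots,l\}}(\lambda)$ as candidates for the {\em generations} $\theta^l_\lambda$ predicted by Lusztig and Williamson. These should have the following properties \cite[Section 2.2]{LW}.
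\begin{enumerate}
\item[(G1)] $\theta_\lambda^0$ is the Weyl character $\chi(\lambda)$.
\item[(G2)] $\theta_\lambda^1$ is the quantum tilting character.
\item[(G3)] $\theta^l_\lambda$ is a positive combination of the $\theta^{l-1}_\mu$.
\item[(G4)] If $\|\lambda\|\le p^{l+1}$, then $\theta^l_\lambda=\theta_\lambda^{l+1}=\dots=\theta_\lambda^\infty$.
\item[(G5)] If $p$ is large, then $\theta^\infty_\lambda=\ch T(\lambda)$.
\end{enumerate}
For the $\gamma^l_\lambda$, property (G2) asks that the sum in Fiebig's theorem has a single term when $\Theta=\{1\}$.

Properties (G2), (G4) and (G5) imply, for large $p$, Andersen's conjecture \cite{A} that $\ch T(\lambda)=\theta^1_\lambda$ whenever $\|\lambda\|<p^2$. Williamson's torsion explosion \cite{W1} does not bear on this statement, because there the rank grows with $p$. Speyer \cite{Sp} found a small counterexample to the related conjecture of James. According to Elias and Hazi \cite[Section 6]{EH}, Speyer and Williamson have now announced explicit counterexamples to Andersen's conjecture, which appear to have no arithmetic component. We know that work only through this report, and we claim no priority for the mere failure of the conjecture. The report leaves open which bound should replace $p^2$.

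In this article we show that no bound $p^{1+\varepsilon}$ with $\varepsilon>0$ independent of $R$ can replace it, and that the obstruction is arithmetic. By a {\em formula} we mean an expression $f$ built with $+$ and $\cdot$ from the constant $1$ and from variables $x_1,\dots,x_m$, each variable being used exactly once. Its {\em width} $n_f$ is $3m$, plus $2$ for each constant, plus $5$ for each addition. We set
$$
Q_f(h):=\prod_{i=1}^m(h_i+1),\qquad
P_f(h):=Q_f(h)\, f\Bigl(\frac{h_1}{h_1+1},\dots,\frac{h_m}{h_m+1}\Bigr).
$$
Then $P_f$ is a non-zero polynomial in $h=(h_1,\dots,h_m)$ with non-negative integer coefficients. We denote by $\cdot_p$ the $p$-dilated dot action of the affine Weyl group.

\begin{MainTheorem}\leavevmode
\begin{enumerate}
\item If $\|\lambda\|\le p^{l+1}$ and $\{1,\dots,l\}\subset\Theta$, then $T_\Theta(\lambda)\cong T_\DN(\lambda)$, and this module has the character of $T(\lambda)$.
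\item Let $f$ be a formula, $n=n_f+1$ and $R=A_{n-1}$. There is a composition $\Phi$ of translation functors with the following property. For all positive integers $h_1,\dots,h_m$ there are elements $w,z$ of the affine Weyl group such that for every prime $p>n$ that divides no $h_i$,
$$
T(z\cdot_p0)\text{ is a direct summand of }\Phi\, T(w\cdot_p0)\iff p\nmid P_f(h).
$$
If such a prime divides $P_f(h)$, then $\ch T(\lambda)\ne\theta^1_\lambda$ for some dominant $\lambda$ with $\|\lambda\|<p\,(h_1+\dots+h_m+3n)$.
\item Let $R$ have rank $r\ge74$. For every sufficiently large prime $p$ there is a dominant weight $\lambda$ with
$$
\|\lambda\|\le r\,p^{1+12/(r-61)}
$$
such that the character of $T(\lambda)$, and of every $T_\Theta(\lambda)$ with $1\in\Theta$, is a sum of at least two quantum tilting characters $\theta^1_\mu$.
\end{enumerate}
\end{MainTheorem}

By part (1), the characters $\gamma^l_\lambda$ satisfy (G1), (G4) and (G5). By part (3) they violate (G2) for all large $p$, in every classical type of large rank. Moreover, given $\varepsilon>0$, part (3) shows that in rank $r>\max(73,61+12/\varepsilon)$ no family at all satisfies (G2), (G4) and (G5), even if the bound $p^2$ for $l=1$ is lowered to $c\,p^{1+\varepsilon}$ with a constant $c>0$ depending on $R$. Part (2) can encode any polynomial equation modulo $p$ (Remark \ref{rem-universal}).

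We do not prove a bound in the other direction. So we leave open whether for each fixed $R$ the two characters agree in some range $\|\lambda\|\le p^{1+\varepsilon(R)}$; we only show that $\varepsilon(R)$ can be at most $12/(r-61)$. We also do not decide whether the $\gamma^l_\lambda$ satisfy (G3).

The proof rests on a three-dimensional Schubert slice in the affine flag variety of $GL_3$. It contains a Hirzebruch surface whose normal class has degrees in the ratio $h:(h+1)$ on two curves. Here $h$ is arbitrary, while the rank stays fixed. We place one such slice for each variable, and we add and multiply these ratios by means of a Bott--Samelson variety. The result is an intersection form of size $1\times1$ with entry $P_f(h)$. The idea of producing torsion as the Euler number of a smooth Bott--Samelson fibre is due to Williamson \cite{W2}, building on \cite{HW,W1}. Our word for addition is modelled on the singularity of Kashiwara and Saito \cite{KS}. An argument of Glibichuk \cite{G} then gives small zeros of a suitable $P_f$ modulo every large prime.

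\section{Torsion at small weights}\label{sec-small}

In this section we prove part (1) of the Main Theorem.

\subsection{The modules $T_\Theta(\lambda)$}
We recall what we need from \cite{F1}. Let $M$ be a module with a Weyl filtration for the quantum group over $\SA$. For a weight $\mu$ let $M_{\delta\mu}$ be the direct sum of the $M_{\mu+j\alpha}$ with $\alpha$ simple and $j>0$. The divided powers define maps $E_\mu\colon M_\mu\to M_{\delta\mu}$ and $F_\mu\colon M_{\delta\mu}\to M_\mu$, and $\im F_\mu$ is a direct summand of the free module $M_\mu$. Put $M_{\{\mu\}}=E_\mu(\im F_\mu)$, and let $\tau_j$ be the $p^j$-th cyclotomic polynomial.

Call $M$ {\em $\Theta$-standard} if, for all $\mu$, the module $E_\mu(M_\mu)/M_{\{\mu\}}$ consists of precisely those elements of $M_{\delta\mu}/M_{\{\mu\}}$ that are killed by a product of $\tau_j$'s with $j\in\Theta$. By \cite[Proposition 4.3]{F1}, $T_\Theta(\lambda)$ is the unique indecomposable $\Theta$-standard module with highest weight $\lambda$. An endomorphism of it is invertible as soon as it is invertible on the $\lambda$-weight space, so its endomorphism ring is local.

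\subsection{Stabilization}

\begin{proposition}\label{prop-stab}
If $\|\lambda\|\le p^{l+1}$ and $\{1,\dots,l\}\subset\Theta$, then $T_\Theta(\lambda)\cong T_\DN(\lambda)$. Moreover, $\ch T_\DN(\lambda)=\ch T(\lambda)$.
\end{proposition}

\begin{proof}
Let $M=T_\DN(\lambda)$ and $j\notin\{1,\dots,l\}$. Every dominant $\nu\le\lambda$ satisfies $\|\nu\|\le p^{l+1}$. Hence the Weyl module with highest weight $\nu$ is irreducible over the quotient field $K_j$ of $\SA/(\tau_j)$. For $j>l$ this follows from the linkage principle \cite{APW}, and for $j=0$ it is classical. So $M\otimes K_j$ is semisimple, and in this module $E_\mu$ is injective on $\im F_\mu$.

Suppose that $\tau_ja=E_\mu(b)$ with $a\in M_{\delta\mu}$ and $b\in\im F_\mu$. Then $b$ vanishes in $M\otimes K_j$. As $\im F_\mu$ is a free direct summand of $M_\mu$, we get $b\in\tau_j\im F_\mu$, hence $a\in M_{\{\mu\}}$. Thus $M_{\delta\mu}/M_{\{\mu\}}$ has no $\tau_j$-torsion. The $\DN$-standard module $M$ is therefore $\Theta$-standard, and the first claim follows.

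The reduction of $M$ modulo $(p,v-1)$ is a tilting module for the algebraic group. Endomorphisms of tilting modules commute with base change, so it has a local endomorphism ring. Hence it is $T(\lambda)$.
\end{proof}

\section{Parity sheaves and tilting characters}

Here we collect the known results that translate our problem into geometry. Sheaves have coefficients in a field $\Bbbk$, which is $\DQ$ or $\DF_p$.

\subsection{Lattice chains}\label{subsec-chains}
Let $e_1,\dots,e_n$ be the standard basis of $\DC((\varpi))^n$, and define $e_j$ for all $j\in\DZ$ by $e_{j-n}=\varpi e_j$. The affine flag variety $\Fl_n$ consists of the chains of lattices $(\Lambda_i)_{i\in\DZ}$ with $\dim\Lambda_i/\Lambda_{i-1}=1$ and $\Lambda_{i-n}=\varpi\Lambda_i$. Let $\pi$ be the map that sends a chain to $\Lambda_0$.

An {\em affine permutation} is a bijection $y$ of $\DZ$ with $y(i+n)=y(i)+n$. We write $y=[y(1),\dots,y(n)]$ and
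$$
y(i)=\bar y(i)+n\,q_i(y)\quad\text{with }1\le\bar y(i)\le n.
$$
The affine Weyl group $W$, with simple reflections $s_0,\dots,s_{n-1}$, is given by the condition $\sum_{i=1}^n q_i(y)=0$. The length is
\begin{equation}\label{eq-length}
\ell(y)=\sum_{1\le i<j\le n}\bigl|\lfloor (y(j)-y(i))/n\rfloor\bigr|,
\end{equation}
see \cite[Section 8.3]{BB}. We identify $y$ with the chain in which $\Lambda_i$ is the closed span of the $e_{y(j)}$ with $j\le i$. Let $(V_i)$ be the chain of the identity, $I$ its stabilizer, and $I^-\subset GL_n(\DC[\varpi^{-1}])$ the opposite Iwahori subgroup.

Suppose that $x(1)<\dots<x(n)$, so that $x$ is minimal in $xS_n$. For $w\ge x$ put
$$
\CB_x=\pi^{-1}(\pi(x)),\qquad \CS_x=\pi^{-1}(I^-\pi(x))=\bigcup_{y\in xS_n}I^-y,\qquad Y_{x,w}=\ol{Iw}\cap\CS_x .
$$
We use the following standard properties of these slices, cf.~\cite{Ku}.
\begin{enumerate}
\item[(S1)] There is a unipotent subgroup $U\subset I$ of dimension $\ell(x)$ such that the action map $U\times\CS_x\to\Fl_n$ is an open embedding. So $Y_{x,w}$ is irreducible of dimension $\ell(w)-\ell(x)$. It meets exactly the orbits $Iy$ with $x\le y\le w$, and the same holds for its open subset $\ol{Iw}\cap I^-x$.
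\item[(S2)] The ordered basis $e_{x(1)},\dots,e_{x(n)}$ of $\Lambda_n/\Lambda_0$ identifies $\CB_x$ with the flag variety $GL_n/B$. For $\sigma\in S_n$ the intersection $Ix\sigma\cap\CS_x$ is the Bruhat cell of $\sigma$ in $\CB_x$.
\end{enumerate}

\subsection{Parity sheaves}
Let $\CE_y$ be the indecomposable self-dual parity sheaf on $\ol{Iy}$. Its restriction to a non-empty $I$-stable open subset of $\ol{Iy}$ is the unique indecomposable parity extension of $\Bbbk_{Iy}[\ell(y)]$ to that subset \cite[Proposition 2.11, Theorem 2.12]{JMW}. This gives the following rule, cf.~\cite[Section 3]{JMW}.
\begin{enumerate}
\item[(P)] Let $\CF$ be a parity complex and $i$ the inclusion of $Iz$. The multiplicity of $\CE_z[-j]$ in $\CF$ is the rank of $\CH^{j-\ell(z)}(i^!\CF)\to\CH^{j-\ell(z)}(i^*\CF)$.
\end{enumerate}
Indeed, for $\CF=\CE_y$ with $y\ne z$ this map is zero. Otherwise a shift of $\Bbbk_{Iz}$ would split off from the restriction of $\CE_y$ to $\bigcup_{y'\ge z}Iy'$.

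For $K\subset\{s_1,\dots,s_{n-1}\}$ let $W_K$ be the subgroup it generates, $w_K$ the longest element of $W_K$, and $\pi_K$ the projection to the corresponding partial affine flag variety. The functor
$$
\Phi_K:=\pi_K^*\pi_{K*}[\ell(w_K)]
$$
preserves parity complexes. It also acts on sheaves on $\CS_x$ and on $\CB_x$, and it commutes with $*$-restriction and $!$-restriction to these subvarieties. We abbreviate $\Phi_{\{s\}}$ by $\Phi_s$.

\subsection{Tilting characters}
We denote the class of $\CE_y$ in the Hecke algebra of $W$ by $b_y$ if $\Bbbk=\DQ$, and by ${}^pb_y$ if $\Bbbk=\DF_p$. These are the Kazhdan--Lusztig basis and the $p$-canonical basis \cite[Part III]{RW1}. The functor $\Phi_K$ induces right multiplication by $b_{w_K}$. The structure constants of the $b_y$ have non-negative coefficients, and ${}^pb_y$ is $b_y$ plus a non-negative combination of other $b_{y'}$, see \cite[Proposition 4.2]{JW}.

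Let $R=A_{n-1}$ and $p>n$. For $y\in W$ the $\bar y(i)$-th coordinate of $y\cdot_p0+\rho$ is $\rho_i+p\,q_i(y)$. Let $W^+$ be the set of $y$ for which $y\cdot_p0$ is dominant. Let $\chi_p$ be the map from the Hecke algebra to $\DZ[X]$ that specializes the parameter to $1$ and sends the standard basis element of $y$ to $\chi(y\cdot_p0)$. Here $\chi$ is defined on all weights by Weyl's formula.

\begin{theorem}[\cite{S1,S2} and \cite{RW1,AMRW,RW2}]\label{thm-char}
For $y\in W^+$ we have $\chi_p(b_y)=\theta^1_{y\cdot_p0}$ and $\chi_p({}^pb_y)=\ch T(y\cdot_p0)$. For $y\notin W^+$ both vanish.
\end{theorem}

Under $\chi_p$, right multiplication by $b_{w_K}$ corresponds to translation onto the walls in $K$ and back. This functor preserves tilting modules \cite[II.7, II.E]{J}, and we denote it by $\Phi_K$ as well.

\section{A Schubert slice with a parameter}\label{sec-gate}

In this section $n=3$. We fix an integer $h\ge1$ that is non-zero in $\Bbbk$, put $a=3-3h$, and consider
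$$
x=[a,2,4],\qquad w=xs_1s_2s_0=[a-3,4,5].
$$
Each of the three reflections increases the length, so $Y:=Y_{x,w}$ has dimension $3$.

\subsection{An equation for the slice}
The conditions
\begin{equation}\label{eq-cond}
\Lambda_1\subset V_2,\qquad \Lambda_2\subset V_4
\end{equation}
are closed and $I$-stable. They hold at $w$, hence on $\ol{Iw}$.

\begin{lemma}\label{lemma-eq}
The variety $\ol{Iw}\cap I^-x$ is the hypersurface $\xi\eta+(\zeta_1\zeta_2)^h=0$ in $\DC^4$, with $x$ as the origin.
\end{lemma}

\begin{proof}
A point of $I^-x$ can be written uniquely as $gx$, where $g\in I^-$ has determinant $1$ and $ge_j-e_j$ is a combination of the $e_{j'}$ with $j'>j$ and $x^{-1}(j')>x^{-1}(j)$. For such a point, \eqref{eq-cond} says that $ge_a\in V_2$, $ge_2\in V_4$ and $ge_4\in V_5$. This means that
$$
ge_a=e_a+\sum_{j=1}^{h-1}c_je_{a+3j}+\xi e_2,\qquad ge_2=e_2+\eta e_3+\zeta_1e_4,\qquad ge_4=e_4+\zeta_2e_5 .
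$$
With $u=\varpi^{-1}$ and $c(u)=1+c_1u+\dots+c_{h-1}u^{h-1}$ we obtain
$$
g=\begin{pmatrix}1&\zeta_1u&0\\ \zeta_2&1&\xi u^h\\ 0&\eta&c(u)\end{pmatrix},\qquad
\det g=c(u)(1-\zeta_1\zeta_2u)-\xi\eta u^h .
$$
So $\det g=1$ is equivalent to $c_j=(\zeta_1\zeta_2)^j$ for all $j$ together with $\xi\eta+(\zeta_1\zeta_2)^h=0$. This is an irreducible threefold. It contains the threefold $\ol{Iw}\cap I^-x$ as a closed subvariety, so the two coincide.
\end{proof}

\begin{lemma}\label{lemma-IC}
The variety $Y\setminus\{x\}$ is a $\Bbbk$-homology manifold. The non-zero cohomology sheaves of $\IC(Y)$ are $\CH^{-3}=\Bbbk_Y$ and $\CH^{-1}=\Bbbk_x$.
\end{lemma}

\begin{proof}
The hypersurface in Lemma \ref{lemma-eq} is the quotient of the cone $\xi'\eta'=\zeta_1\zeta_2$ by the $h$-th roots of unity, acting with opposite weights on $\xi'$ and $\eta'$. As $h$ is invertible in $\Bbbk$, it is a $\Bbbk$-homology manifold away from the origin. By (S1) the same holds for $Y\setminus\{x\}$. The link of the cone is $S^2\times S^3$. The roots of unity act trivially on its cohomology, as they lie in a connected group. So the link of $x$ in $Y$ has the $\Bbbk$-cohomology of $S^2\times S^3$, and the second claim follows.
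\end{proof}

\subsection{The normal class}
Let $Z=Y\cap\CB_x$. By \eqref{eq-cond} it is contained in the surface of flags in $\lgl e_a,e_2,e_4\rgl$ whose line lies in $\lgl e_a,e_2\rgl$. This surface is the Schubert variety of $s_1s_2$, and $xs_1s_2<w$, so it equals $Z$. Let $\CL_i=\Lambda_i/\Lambda_{i-1}$ be the tautological line bundles. Then $\omega'=-c_1(\CL_1)$ and $\omega''=c_1(\CL_3)$ form a basis of $H^2(Z)$, and
\begin{equation}\label{eq-int}
\int_Z\omega'^2=0,\qquad\int_Z\omega'\omega''=\int_Z\omega''^2=1 .
\end{equation}
Let $j\colon Z\to Y$ be the inclusion. The next result is the step at which $h$ enters.

\begin{proposition}\label{prop-gate}
There are decompositions
$$
j^!\IC(Y)\cong\Bbbk_Z[1]\oplus\Bbbk_x[-1],\qquad j^*\IC(Y)\cong\Bbbk_Z[3]\oplus\Bbbk_x[1]
$$
such that the component $\Bbbk_Z[1]\to\Bbbk_Z[3]$ of the natural morphism $j^!\IC(Y)\to j^*\IC(Y)$ is the class $\omega'+h\omega''$.
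\end{proposition}

\begin{proof}
By Lemma \ref{lemma-IC} there is a triangle $\Bbbk_Z[3]\to j^*\IC(Y)\to\Bbbk_x[1]\to\Bbbk_Z[4]$. The last arrow lies in $H^3_{\{x\}}(Z)$, which vanishes as $Z$ is a smooth surface. This gives the second decomposition, and the first is its dual.

Put $Y^\circ=Y\setminus\{x\}$. Let $\DT$ be the product of the diagonal torus with the loop rotations. It acts on $e_i$ by a character $\varepsilon_i$, and $\varepsilon_{i-3}=\varepsilon_i+\delta$. By Poincar\'e duality, the divisor $Z\setminus\{x\}$ has a class $\nu\in H^2_\DT(Y^\circ)$ that vanishes on its complement. Over $Z\setminus\{x\}$, the component that we have to compute is a non-zero scalar times the restriction of $\nu$. We determine its degrees on two curves that avoid $x$.

The $\DT$-fixed points of $Z\setminus\{x\}$ are
$$
y_0=[2,4,a],\qquad y'=[2,a,4],\qquad y''=[a,4,2].
$$
The flags with line $\lgl e_2\rgl$ form a curve $C'$ of class $\omega'$ that joins $y_0$ and $y'$. The flags in $Z$ whose plane contains $e_4$ form a curve $C''$ of class $\omega''$ that joins $y_0$ and $y''$. Their tangent weights at $y_0$ are $\beta=\varepsilon_a-\varepsilon_4$ and $\alpha=\varepsilon_a-\varepsilon_2$, respectively. Note that $\alpha,\beta,\delta$ are linearly independent over $\Bbbk$.

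As $\ol{Iw}$ is normal and $\ell(y_0)=\ell(w)-1$, the variety $Y$ is smooth at $y_0$. The normal weight of $Z$ there is the weight of the curve from $y_0$ to $w$. So
$$
\nu|_{y_0}=\varepsilon_2-\varepsilon_{a-3}=-\alpha-\delta .
$$
If $d'$ and $d''$ are the degrees of $\nu$ on $C'$ and $C''$, then
$$
\nu|_{y'}=-\alpha-\delta-d'\beta,\qquad \nu|_{y''}=-\alpha-\delta-d''\alpha .
$$

Exchanging the values $1$ and $2$ in $y'$ gives $[1,a,5]=xs_1s_0$, and $y'<[1,a,5]<w$. Exchanging the values $2$ and $3$ in $y''$ gives $[a-1,4,3]>y''$. This element is smaller than $w$, as it arises from $w$ by undoing the inversion of the values $5$ and $3$. The corresponding root curves give $\DT$-stable affine lines in $Y^\circ$ that meet $Z$ only in $y'$ and only in $y''$, respectively. Their weights are
$$
\varepsilon_2-\varepsilon_1=\beta-\alpha-\delta\qquad\text{and}\qquad\varepsilon_3-\varepsilon_2=\alpha-h\delta .
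$$
The class $\nu$ vanishes on the punctured lines. By the Gysin sequence, $\nu|_{y'}$ is a multiple of $\beta-\alpha-\delta$ and $\nu|_{y''}$ is a multiple of $\alpha-h\delta$. This forces
$$
d'=-1,\qquad d''=-1-1/h .
$$
We rescale the first decomposition so that the degrees of our component become $h$ and $h+1$. By \eqref{eq-int} it is then $\omega'+h\omega''$.
\end{proof}

\section{Formulas and Bott--Samelson fibres}\label{sec-circ}

This section takes place in a finite flag variety. We realize addition and multiplication by words in the simple reflections. Permutations are written in one-line notation, so right multiplication by $s_i$ exchanges the entries in positions $i$ and $i+1$.

\subsection{The word of a formula}

\begin{definition}\label{def-word}
To a formula $f$ we attach a partition of $\{1,\dots,n_f\}$ into intervals, called {\em blocks}, and a word $\ul t$ whose letters are divided into {\em crossings} and {\em contacts}. When data are placed side by side, their indices are shifted accordingly.
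\begin{enumerate}
\item The constant $1$ has one block of size $2$ and the empty word.
\item A variable has one block of size $3$, called its {\em gate}, and the empty word.
\item For $f_1\cdot f_2$ we place the blocks of $f_2$ to the right of those of $f_1$. The word is $\ul t_1\,\ul t_2\,s_{n_{f_1}}$, and the last letter is a contact.
\item For $f_1+f_2$ we take, from left to right, a new block $A$ of size $3$, the blocks of $f_1$, the blocks of $f_2$, and a new block $C$ of size $2$. With $e=3+n_{f_1}+n_{f_2}$ the word is
$$
\ul t_1\;\ul t_2\;s_3\,s_e\;\ul u\;s_3\,s_e .
$$
The four single letters are contacts. The word $\ul u$ consists of $n_{f_1}n_{f_2}$ crossings. It is a reduced word for the permutation that exchanges the segments of $f_1$ and $f_2$ and keeps the order inside each of them.
\end{enumerate}
\end{definition}

Let $L$ be the Levi subgroup of block diagonal matrices and $W_L$ its Weyl group. Let $\sigma$ be the product of all crossings.

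\begin{lemma}\label{lemma-force}\leavevmode
\begin{enumerate}
\item The crossings form a reduced word for $\sigma$. The one-line notation of $\sigma$ lists the blocks one after another in some order, each of them increasingly.
\item The first and the last block keep their positions under $\sigma$.
\item The only subword of $\ul t$ with product in $W_L\sigma$ consists of all the crossings.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) are immediate by induction. We prove (3) by induction too. For $f_1\cdot f_2$, the last letter is the only one that mixes the two segments, so it must be omitted.

For $f_1+f_2$ we colour the entries $A$, $1$, $2$, $C$ according to their initial segment. After any subword of $\ul t_1\ul t_2$ the colours still appear in this order. At the end they must appear in the order $A,2,1,C$. Suppose that the first $s_3$ is used. It puts an entry of colour $1$ into position $3$. Only the second $s_3$ can remove it, and then it ends in position $4$, where colour $2$ is required. So the first $s_3$ is omitted, and then the second must be omitted as well. By symmetry both letters $s_e$ are omitted. Moving all entries of colour $2$ past all entries of colour $1$ requires every letter of $\ul u$. What remains is the condition (3) for $\ul t_1$ and for $\ul t_2$.
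\end{proof}

\subsection{The class of a formula}
For a block $J$ of size at most $2$ let $Z_J$ be the flag variety of $\DC^J$. For a block of size $3$ let $Z_J$ be the surface of flags whose line lies in the span of the first two basis vectors. We view $Z_f=\prod_JZ_J$ inside the $L$-orbit of the base flag. It carries tautological line bundles $\CL_i$, and we put
$$
\omega'_J=-c_1(\CL_{\min J}),\qquad\omega''_J=c_1(\CL_{\max J}).
$$
If $|J|=2$, both are the class of a point. If $|J|=3$, they satisfy \eqref{eq-int}. We write $\omega'_f$ for the class $\omega'$ of the first block and $\omega''_f$ for the class $\omega''$ of the last block.

Consider a contact $s_i$, and let $\sigma'$ be the product of the crossings that precede it. The {\em class of the contact} is $c_1(\CL_{\sigma'(i)})-c_1(\CL_{\sigma'(i+1)})$. The {\em class of the gate} $J$ of the variable $x_i$ is $\omega_J'+h_i\omega_J''$. Let $\kappa_f$ be the product of the classes of all contacts and all gates.

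\begin{lemma}\label{lemma-value}
The class $\kappa_f$ has degree $2\dim Z_f-2$, and
$$
\int_{Z_f}\kappa_f\,\omega_f'=P_f(h),\qquad\int_{Z_f}\kappa_f\,\omega_f''=Q_f(h).
$$
\end{lemma}

\begin{proof}
For the constant $1$ both integrals are $1$. For the variable $x_i$ they are $h_i$ and $h_i+1$. In the inductive step we use the indices $1,2$ for $f_1,f_2$, and we read off the classes of the new contacts from Lemma \ref{lemma-force}(2). For a product we have
$$
\kappa_f=\kappa_1\kappa_2\,(\omega''_1+\omega'_2).
$$
For degree reasons the two integrals are $P_1P_2$ and $Q_1Q_2$. For a sum we have
$$
\kappa_f=\kappa_1\kappa_2\,(\omega''_A+\omega'_1)(\omega''_2+\omega'_C)(\omega''_A+\omega'_2)(\omega''_1+\omega'_C).
$$
Integration over $Z_1\times Z_2$ leaves the class
$$
(Q_1\omega''_A+P_1\omega'_C)(Q_2\omega''_A+P_2\omega'_C)
$$
on $Z_A\times Z_C$. By \eqref{eq-int} its integrals against $\omega'_A$ and $\omega''_C$ are $P_1Q_2+Q_1P_2$ and $Q_1Q_2$. The claim on the degree is visible in both formulas for $\kappa_f$.
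\end{proof}

From now on let $n=n_f+1$. We add a block of size $1$ on the left, shift all indices by one, and append a contact $s_1$ to the word. We keep the symbols $\ul t$, $L$, $\sigma$ and $Z_f$ for the new data. Parts (1) and (3) of Lemma \ref{lemma-force} remain true, by the argument for a product. The new contact has the class $\omega'_f$. Let $c$ be the number of contacts, $m$ the number of gates and $D=\dim Z_f$. Then Lemma \ref{lemma-value} gives
\begin{equation}\label{eq-value}
c+m=D,\qquad \int_{Z_f}\ \prod(\text{classes of contacts and gates})=P_f(h).
\end{equation}

\subsection{A smooth fibre}
By Lemma \ref{lemma-force}(1) we have $\sigma^{-1}W_L\sigma=W_K$ for a set $K$ of simple reflections. The element $\hat\sigma=\sigma w_K$ has length $\ell(\sigma)+\ell(w_K)$, and it is the longest element of $\sigma W_K=W_L\sigma$. Write $\ul t=t_1\cdots t_N$ and
$$
\Psi=\Phi_K\circ\Phi_{t_N}\circ\dots\circ\Phi_{t_1}.
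$$
Let $i$ be the inclusion of the Bruhat cell of $\hat\sigma$ into $GL_n/B$. The following is an instance of Williamson's Euler class method \cite{W2}.

\begin{proposition}\label{prop-fibre}
Let $Z'\subset Z_f$ be obtained by replacing some of the factors $Z_J$ by their base points. Let $d=\dim Z'$ and $\CF=\Psi(\Bbbk_{Z'}[d])$. Then
$$
\CH^{j-\ell(\hat\sigma)}(i^!\CF)_{\hat\sigma}\cong H^{j+d-c}(Z'),\qquad
\CH^{j-\ell(\hat\sigma)}(i^*\CF)_{\hat\sigma}\cong H^{j+d+c}(Z'),
$$
compatibly with the action of $H^*(Z')$. The natural map between these spaces is, up to sign, multiplication by the product of the classes of all contacts.
\end{proposition}

\begin{proof}
Let $\tilde Z$ be the variety of tuples of flags $(F_0,\dots,F_{N+1})$ such that $F_0\in Z'$, the flags $F_{b-1}$ and $F_b$ are equal or in relative position $t_b$ for $1\le b\le N$, and $\pi_K(F_N)=\pi_K(F_{N+1})$. It is a smooth projective $B$-variety. If $\mu$ is the projection to the last flag, then $\CF=\mu_*\Bbbk[\dim\tilde Z]$. Let $\Sigma$ be the opposite cell through $\hat\sigma$. By $B$-equivariance, $M=\mu^{-1}(\Sigma)$ is smooth of dimension $\dim\tilde Z-\ell(\hat\sigma)=d+c$.

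We first determine the fibre $M_0=\mu^{-1}(\hat\sigma)$. It consists of the tuples $(F_0,\dots,F_N)$ with $\pi_K(F_N)=\pi_K(\sigma)$. Those for which $F_0$ is the base flag form a projective variety with an action of the diagonal torus. Its fixed points are the subwords of $\ul t$ with product in $\sigma W_K$. By Lemma \ref{lemma-force}(3) there is only one, so this variety is a point. The group $L$ fixes $\pi_K(\sigma)$, and $Z'$ lies in the $L$-orbit of the base flag. Hence
$$
M_0=\{(g\sigma_0B,\dots,g\sigma_NB)\mid g\in L,\ gB\in Z'\}\cong Z',
$$
where $\sigma_b$ is the product of the crossings among $t_1,\dots,t_b$. Under this isomorphism the $a$-th tautological line bundle of $F_b$ becomes $\CL_{\sigma_b(a)}$.

For each contact $t_b$ consider the divisor $F_{b-1}=F_b$ in $\tilde Z$. These $c$ divisors are smooth and $B$-stable, and they meet transversally. Their intersection $\tilde Z_0$ contains $M_0$. As $\hat\sigma$ is maximal in $W_L\hat\sigma$, the image $\mu(\tilde Z_0)$ is the Schubert variety of $\hat\sigma$, and this meets $\Sigma$ only in $\hat\sigma$. So $M_0=\tilde Z_0\cap M$, and this intersection is transversal by $B$-equivariance. The normal bundle of $M_0$ in $M$ is therefore the sum of the normal bundles of the divisors. For a contact $t_b=s_a$ this summand is $\CL_{\sigma_b(a)}^{-1}\otimes\CL_{\sigma_b(a+1)}$, whose Chern class is minus the class of the contact.

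The two stalks in the statement are $H^{j+d+c}_{M_0}(M)$ and $H^{j+d+c}(M_0)$. The Thom isomorphism identifies the first with $H^{j+d-c}(M_0)$, and it identifies the natural map with multiplication by the Euler class of the normal bundle.
\end{proof}

\section{Multiplicities that evaluate a formula}\label{sec-mult}

We now insert the slice of Section \ref{sec-gate} into each gate. We keep the formula $f$, the integer $n=n_f+1$ and the blocks. We fix positive integers $h_1,\dots,h_m$ that are non-zero in $\Bbbk$.

\subsection{The elements $x$, $w$ and $z$}
Choose integers $q_1<\dots<q_n$ with sum zero and with the following differences. If $\{i,i+1,i+2\}$ is the gate of $x_j$, then $q_{i+1}-q_i=h_j$ and $q_{i+2}-q_{i+1}=1$. The difference $q_2-q_1$ lies between $2$ and $n+1$, and all remaining differences $q_{i+1}-q_i$ equal $2$. The freedom in $q_2-q_1$ allows us to make the sum zero. Note that
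\begin{equation}\label{eq-spread}
q_n-q_1\le h_1+\dots+h_m+3n-3 .
\end{equation}
Define $x\in W$ by
$$
x(i)=n+1-i+nq_i\qquad(1\le i\le n),
$$
so that $x(1)<\dots<x(n)$. Let $w\in W$ be obtained from $x$ by replacing the three entries $(a_1,a_2,a_3)$ in each gate by $(a_1-n,\,a_3,\,a_2+n)$. Finally put $z=x\hat\sigma$. From the coordinates of $y\cdot_p0+\rho$ one sees that $w$ and all elements of $xS_n$ lie in $W^+$.

\subsection{A product decomposition}
The next lemma is an affine instance of an interval pattern embedding in the sense of \cite{WY}.

\begin{lemma}\label{lemma-product}
The variety $Y_{x,w}$ is isomorphic to the product of the threefolds $Y$ of Section \ref{sec-gate} with the parameters $h_1,\dots,h_m$. Under this isomorphism, $Y_{x,w}\cap\CB_x$ is the subvariety $\prod_{J\text{ a gate}}Z_J$ of $GL_n/B$.
\end{lemma}

\begin{proof}
For a block $J$ consider the $\DC((\varpi))$-span of the $e_{n+1-i}$ with $i\in J$. We identify it with $\DC((\varpi))^{|J|}$, preserving the order of the basis vectors. Given chains $\Lambda^J$ in these spaces, put
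$$
\Lambda_i=\bigoplus_J\Lambda^J_{|J\cap[1,i]|}\qquad(0\le i\le n).
$$
This defines a closed embedding $\iota\colon\prod_J\Fl_{|J|}\to\Fl_n$. It maps products of $I$-orbits into $I$-orbits, and products of $I^-$-orbits into $I^-$-orbits. We have $x=\iota((x_J))$ and $w=\iota((w_J))$ for affine permutations $x_J$ and $w_J$. If $J$ is not a gate, then $x_J=w_J$. If $J$ is the gate of the $j$-th variable, then $(x_J,w_J)$ is the pair of Section \ref{sec-gate} for $h=h_j$, up to multiplication by a power of $\varpi$.

We claim that $\ell(w)-\ell(x)=3m$. Let $y\in\{x,w\}$, and let $i<j$ lie in different blocks. Then $\bar y(i)>\bar y(j)$ and $q_i(y)<q_j(y)$, so this pair contributes $q_j(y)-q_i(y)-1$ to \eqref{eq-length}. The sum of the $q_i(y)$ over a block is the same for $x$ and $w$. Hence these pairs contribute equally to both lengths. The pairs inside a block $J$ contribute $\ell(y_J)$, and the claim follows.

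So $\iota(\prod Y_{x_J,w_J})$ is a subvariety of the irreducible variety $Y_{x,w}$, and both have dimension $3m$. Therefore $Y_{x,w}$ is contained in the closed set $\iota(\prod\ol{Iw_J})$. A point of $\prod I^-y_J$ is mapped into $\CS_x$ if and only if $\iota((y_J))\in xS_n$, that is, if and only if $y_J\in x_JS_{|J|}$ for all $J$. Hence $Y_{x,w}=\iota(\prod Y_{x_J,w_J})$. The second statement follows from the definition of $\iota$.
\end{proof}

\subsection{The intersection form}
Let $\Phi_0$ be the composition of the following functors, taken over all blocks that are not gates. For a block $\{i,i+1\}$ we take $\Phi_{s_i}$, and for a block $\{i,i+1,i+2\}$ we take $\Phi_{s_{i+1}}\circ\Phi_{s_i}$. Put
$$
\Phi=\Psi\circ\Phi_0 .
$$
This functor depends only on $f$.

\begin{theorem}\label{thm-mult}
The multiplicity of $\CE_z$ in $\Phi\,\CE_w$ is $1$ if $P_f(h)\ne0$ in $\Bbbk$, and it is $0$ otherwise. No other shift of $\CE_z$ occurs.
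\end{theorem}

\begin{proof}
Let $\CG=\IC(Y_{x,w})$. By Lemma \ref{lemma-product} it is an exterior product of the complexes in Lemma \ref{lemma-IC}. So its stalks lie in degrees of one parity. By (S1) the intersection cohomology complex of $\ol{Iw}$ is a parity complex on the open subset $\bigcup_{x\le y\le w}Iy$. It is indecomposable there, so it agrees with $\CE_w$ on this subset. Hence $\CE_w|_{\CS_x}\cong\CG[\ell(x)]$.

Let $j\colon\CB_x\to\CS_x$ be the inclusion, and let $i$ be as in Proposition \ref{prop-fibre}. By (P), (S1) and (S2), the multiplicity of $\CE_z[-b]$ is the rank of the natural map
\begin{equation}\label{eq-form}
\CH^{b-\ell(\hat\sigma)}(i^!\,\Phi\, j^!\CG)\longrightarrow\CH^{b-\ell(\hat\sigma)}(i^*\,\Phi\, j^*\CG).
\end{equation}

For a set $S$ of gates let $Z_S\subset Z_f$ be obtained by replacing $Z_J$ by its base point for every gate $J\notin S$. Put $d_S=\dim Z_S$. The effect of $\Phi_0$ is to add the factors $Z_J$ for the blocks that are not gates. So Proposition \ref{prop-gate} gives
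$$
\Phi_0\,j^!\CG\cong\bigoplus_S\Bbbk_{Z_S}[d_S-m],\qquad
\Phi_0\,j^*\CG\cong\bigoplus_S\Bbbk_{Z_S}[d_S+m].
$$
For the set of all gates we have $Z_S=Z_f$. The component of the natural morphism between these two summands is, up to sign, the product of the classes of the gates.

We apply Proposition \ref{prop-fibre} and use $c+m=D$. Then \eqref{eq-form} becomes a map
$$
\bigoplus_SH^{b+d_S-D}(Z_S)\longrightarrow\bigoplus_SH^{b+d_S+D}(Z_S).
$$
We have $d_S\le D$, with equality only for the set of all gates. So the source vanishes for $b<0$ and the target vanishes for $b>0$. For $b=0$ we are left with a map $H^0(Z_f)\to H^{2D}(Z_f)$. Up to sign it is multiplication by the classes of all gates and all contacts. By \eqref{eq-value} it is the scalar $\pm P_f(h)$.
\end{proof}

\section{Small zeros and tilting modules}

It remains to find a formula for which $P_f$ has a small zero modulo every large prime, and to return to representations.

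\subsection{Small zeros}
For $k\ge2$ let $f_k$ be the formula
$$
(a_1+a_2)(a_3+a_4)+(a_5+a_6)(a_7+a_8),
$$
in which each $a_i$ is a product of $k$ variables. It has $8k$ variables and width $24k+25$. The proof of the next lemma adapts Glibichuk's treatment of sums of reciprocals \cite{G}.

\begin{lemma}\label{lemma-zeros}
For every sufficiently large prime $p$ there are positive integers $h_1,\dots,h_{8k}<p^{1/(2k-1)}$ such that $p$ divides $P_{f_k}(h)$.
\end{lemma}

\begin{proof}
Let $H=\lfloor(p/k)^{1/(2k-1)}\rfloor$. We may assume that $H\ge4$. For a set $S$ of $k$ primes in the open interval $(H/2,H)$ put $\Pi_S=\prod_{h\in S}h$ and $\Pi^+_S=\prod_{h\in S}(h+1)$. Let $A\subset\DF_p$ be the set of the residues $\Pi_S/\Pi_S^+$.

Different sets $S$ and $S'$ give different residues. To see this, consider the integer
$$
\Pi_S\Pi^+_{S'}-\Pi_{S'}\Pi^+_S=\Pi_S(\Pi^+_{S'}-\Pi_{S'})-\Pi_{S'}(\Pi^+_S-\Pi_S).
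$$
Each $h+1$ is even and at most $H$, so its prime factors are at most $H/2$. Hence a prime in $S\setminus S'$ divides only the first term on the left, and the integer is non-zero. Both terms on the right lie strictly between $0$ and $kH^{2k-1}\le p$. So the integer is not divisible by $p$. Chebyshev's estimate now gives $|A|\ge c_k(H/\log H)^k$ with $c_k>0$. As $k/(2k-1)>1/2$, we have $|A|^2>p$ for large $p$.

For $\xi\in\DF_p^\times$ let $E(\xi)$ be the number of solutions of $a+\xi b=a'+\xi b'$ in $A^4$. Then $E(\xi)=E(-\xi)$ and
$$
\sum_\xi E(\xi)=(p-1)|A|^2+|A|^2(|A|-1)^2 .
$$
So some $\xi$ satisfies $E(\xi)\le|A|^2+|A|^4/p<2|A|^4/p$. By the Cauchy--Schwarz inequality, each of the sets $A+\xi A$ and $A-\xi A$ has more than $p/2$ elements, and hence meets its own negative. We obtain $a_1,\dots,a_8\in A$ with
$$
a_1+a_2=-\xi(a_7+a_8),\qquad a_5+a_6=\xi(a_3+a_4).
$$
These elements make $f_k$ vanish in $\DF_p$.
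\end{proof}

\subsection{Levi subsystems}

\begin{lemma}\label{lemma-Levi}
Let $R'\subset R$ be generated by a set of simple roots, and let $\lambda'$ be the restriction of a dominant weight $\lambda$ to $R'$. If $\ch T(\lambda)=\theta^1_\lambda$, then $\ch T(\lambda')=\theta^1_{\lambda'}$.
\end{lemma}

\begin{proof}
On modules with weights $\le\lambda$ consider the exact functor that takes the sum of the weight spaces for the weights in $\lambda+\DZ R'$. It sends a Weyl module or a dual Weyl module to the corresponding module for $R'$ or to zero. It follows that it preserves tilting modules and is surjective on homomorphisms between them. So it sends the indecomposable tilting module with highest weight $\lambda$ to the one with highest weight $\lambda'$. This is Donkin's argument \cite[Proposition 1.5]{D}, and it applies to the algebraic group and to the quantum group alike. The effect of the functor on a character depends only on that character.
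\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}
Part (1) is Proposition \ref{prop-stab}.

For part (2) we take $\Phi$, $w$ and $z$ from Section \ref{sec-mult}. Let $b$ be the product of elements $b_{w_K}$ by which $\Phi$ acts on the Hecke algebra, and write ${}^pb_w\,b=\sum_ym_y\,{}^pb_y$. By Theorem \ref{thm-char},
\begin{equation}\label{eq-dec}
\ch\Phi\,T(w\cdot_p0)=\chi_p({}^pb_w\,b)=\sum_{y\in W^+}m_y(1)\,\ch T(y\cdot_p0).
\end{equation}
Theorem \ref{thm-mult} for $\Bbbk=\DF_p$ says that $m_z=1$ if $p\nmid P_f(h)$ and that $m_z=0$ otherwise. Tilting modules are determined by their characters, so the equivalence in (2) follows.

Now suppose that $p$ divides $P_f(h)$. As $P_f(h)$ is a positive integer, Theorem \ref{thm-mult} for $\Bbbk=\DQ$ shows that $b_z$ occurs in $b_wb$. By positivity it occurs in ${}^pb_w\,b$. So $\theta^1_{z\cdot_p0}$ occurs when \eqref{eq-dec} is expanded in quantum tilting characters. Since $m_z=0$, there is some $y\in W^+$ with $y\ne z$ and $m_y\ne0$ such that $\theta^1_{z\cdot_p0}$ occurs in $\ch T(y\cdot_p0)$. For $\lambda=y\cdot_p0$ we thus have $\ch T(\lambda)\ne\theta^1_\lambda$.

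To bound $\lambda$, note that the conditions $V_{n(q_1+1)}\subset\Lambda_n\subset V_{n(q_n+1)}$ hold at $w$. They are closed and $I$-stable, and they involve only the image of a chain under $\pi$. So they hold on the support of $\Phi\,\CE_w$, and in particular at $y$. This means that $q_1\le q_i(y)\le q_n$ for $1\le i\le n$. By \eqref{eq-spread},
$$
\|\lambda\|\le p(q_n-q_1)+n-1<p\,(h_1+\dots+h_m+3n).
$$

For part (3) put $k=\lfloor(r-26)/24\rfloor\ge2$ and $n=24k+26\le r$. Then $2k-1\ge(r-61)/12$. Let $p$ be large. We apply part (2) to the formula $f_k$ and the integers of Lemma \ref{lemma-zeros}. This gives a dominant weight $\lambda'$ for $A_{n-1}$ with
$$
\ch T(\lambda')\ne\theta^1_{\lambda'},\qquad\|\lambda'\|<p\,(8k\,p^{1/(2k-1)}+3n).
$$
The root system $R$ is classical, so its Dynkin diagram contains $A_{n-1}$. Let $\lambda$ agree with $\lambda'$ on this subdiagram and vanish on the other simple coroots. By Lemma \ref{lemma-Levi} we have $\ch T(\lambda)\ne\theta^1_\lambda$, so $\ch T(\lambda)$ is a sum of at least two quantum tilting characters. The coefficients of $\alpha_0^\vee$ are at most $2$, and $16k<r$. So for large $p$
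$$
\|\lambda\|\le2(\|\lambda'\|+r)\le r\,p^{1+1/(2k-1)}\le r\,p^{1+12/(r-61)}\le p^2 .
$$
By part (1), $T_\Theta(\lambda)$ has the same character as $T(\lambda)$ whenever $1\in\Theta$.
\end{proof}

\begin{remark}
Short formulas give examples in small rank. For $f=x_1+1$ we have $n=11$ and $P_f=2h_1+1$. Taking $h_1=(p-1)/2$, we see that for $SL_{11}$ and every prime $p>11$ the two characters differ at a weight with $\|\lambda\|<p^2/2+33p$. For $f=x_1+x_2$ we have $n=12$ and $2P_f+1=(2h_1+1)(2h_2+1)$. Weil's bound for Kloosterman sums gives a zero modulo $p$ with $h_1,h_2=O(p^{3/4}\log p)$. So for $SL_{12}$ the characters differ at a weight with $\|\lambda\|=O(p^{7/4}\log p)$. Thus already for this group no bound of the form $c\,p^2$ is valid.
\end{remark}

\begin{remark}\label{rem-universal}
Let $g$ be any non-zero polynomial with integer coefficients. We can write $g$ as a formula by using a new variable for each occurrence of a variable of $g$ and for each occurrence of $-1$. Every element of $\DF_p\setminus\{0,1\}$ has the form $h/(h+1)$ with $p\nmid h(h+1)$. So there are one group $SL_n$ and one functor $\Phi$, depending only on $g$, with the following property. For all $p>n$, the multiplicities in part (2) decide which points with coordinates in $\DF_p\setminus\{0,1\}$ lie on the hypersurface $g=0$. For example, the tilting characters of a single group encode the points of a given elliptic curve over all large prime fields.
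\end{remark}

\begin{remark}
The failure propagates to the higher generations. Suppose that a family satisfies (G2) and the tensor product rule $\theta^l_{(p-1)\rho+p\mu}=\chi((p-1)\rho)\,(\theta_\mu^{l-1})^{[1]}$, where $[1]$ is the Frobenius twist. The modular tilting characters obey the same rule \cite{D}. Take $\lambda$ as in part (3) and define $\lambda_l$ by $\lambda_l+\rho=p^{l-1}(\lambda+\rho)$. Then $\|\lambda_l\|\le r\,p^{l+12/(r-61)}$, and part (1) gives $\gamma^l_{\lambda_l}=\ch T(\lambda_l)\ne\theta^l_{\lambda_l}$ for every $l\ge1$.
\end{remark}

\begin{thebibliography}{AMRW}

\bibitem[AMRW]{AMRW} P.~Achar, S.~Makisumi, S.~Riche, G.~Williamson, {\em Koszul duality for Kac--Moody groups and characters of tilting modules}, J. Amer. Math. Soc. {\bf 32} (2019), 261--310.

\bibitem[A]{A} H.~H.~Andersen, {\em Filtrations and tilting modules}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 30} (1997), 353--366.

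\bibitem[APW]{APW} H.~H.~Andersen, P.~Polo, K.~Wen, {\em Representations of quantum algebras}, Invent. Math. {\bf 104} (1991), 1--59.

\bibitem[BB]{BB} A.~Bj\"orner, F.~Brenti, {\em Combinatorics of Coxeter groups}, Springer, 2005.

\bibitem[D]{D} S.~Donkin, {\em On tilting modules for algebraic groups}, Math. Z. {\bf 212} (1993), 39--60.

\bibitem[EH]{EH} B.~Elias, A.~Hazi, {\em Matrix recursion for exotic realizations}, arXiv:2612.14064.

\bibitem[F1]{F1} P.~Fiebig, {\em Tilting modules and torsion phenomena}, arXiv:2009.08677.

\bibitem[F2]{F2} P.~Fiebig, {\em Quantum tilting modules over local rings}, arXiv:2207.14516.

\bibitem[G]{G} A.~A.~Glibichuk, {\em Combinational properties of sets of residues modulo a prime and the Erd\H{o}s--Graham problem}, Math. Notes {\bf 79} (2006), 356--365.

\bibitem[HW]{HW} X.~He, G.~Williamson, {\em Soergel calculus and Schubert calculus}, arXiv:1502.04914.

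\bibitem[J]{J} J.~C.~Jantzen, {\em Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[JW]{JW} L.~T.~Jensen, G.~Williamson, {\em The $p$-canonical basis for Hecke algebras}, arXiv:1510.01556.

\bibitem[JMW]{JMW} D.~Juteau, C.~Mautner, G.~Williamson, {\em Parity sheaves}, J. Amer. Math. Soc. {\bf 27} (2014), 1169--1212.

\bibitem[KS]{KS} M.~Kashiwara, Y.~Saito, {\em Geometric construction of crystal bases}, Duke Math. J. {\bf 89} (1997), 9--36.

\bibitem[Ku]{Ku} S.~Kumar, {\em Kac--Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.

\bibitem[LW]{LW} G.~Lusztig, G.~Williamson, {\em Billiards and tilting characters for $\mathrm{SL}_3$}, SIGMA {\bf 14} (2018), 015.

\bibitem[RW1]{RW1} S.~Riche, G.~Williamson, {\em Tilting modules and the $p$-canonical basis}, Ast\'erisque {\bf 397} (2018).

\bibitem[RW2]{RW2} S.~Riche, G.~Williamson, {\em Smith--Treumann theory and the linkage principle}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 136} (2022), 225--292.

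\bibitem[S1]{S1} W.~Soergel, {\em Kazhdan--Lusztig polynomials and a combinatoric for tilting modules}, Represent. Theory {\bf 1} (1997), 83--114.

\bibitem[S2]{S2} W.~Soergel, {\em Character formulas for tilting modules over Kac--Moody algebras}, Represent. Theory {\bf 2} (1998), 432--448.

\bibitem[Sp]{Sp} L.~Speyer, {\em The minimal counterexample to James's conjecture}, arXiv:2601.08218.

\bibitem[W1]{W1} G.~Williamson, {\em Schubert calculus and torsion explosion}, J. Amer. Math. Soc. {\bf 30} (2017), 1023--1046.

\bibitem[W2]{W2} G.~Williamson, {\em On torsion in the intersection cohomology of Schubert varieties}, J. Algebra {\bf 475} (2017), 207--228.

\bibitem[WY]{WY} A.~Woo, A.~Yong, {\em Governing singularities of Schubert varieties}, J. Algebra {\bf 320} (2008), 495--520.

\end{thebibliography}

\end{document}
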